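\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\ext}{\mathrm{ext}}

\title{Fully Dynamic Greedy Maximal Independent Set\\ in Near-Optimal Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A fully dynamic algorithm for maximal independent set (MIS) keeps an MIS of an $n$-vertex graph up to date as edges come and go. Chechik and Zhang [FOCS 2019] maintained the greedy MIS of a random order in $O(\log^4n)$ expected time against an oblivious adversary. By keeping several orders and answering queries from one that is up to date, they obtained $O(\log^6n)$ worst-case time with high probability. Work of Blelloch et al.\ [arXiv 2026] lowers these bounds to $O(\log^3n)$ and $O(\log^5n)$.

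We determine the price of the high-probability guarantee. With $K\le\log n$ random orders and constant query time, the optimal worst-case update time is $(n^{1/K}\log n)^{\Theta(1)}$. With $\log n$ orders we achieve $O(\log n)$, and we prove a lower bound of $\Omega(\log n/\log\log n)$. With a single order the worst-case time must be polynomial, although the expected time can be constant. The lower bounds are unconditional and hold in the cell-probe model.
\end{abstract}

\section{Introduction}
A set of vertices of a graph $G=(V,E)$ is a maximal independent set (MIS) if it spans no edge and dominates all other vertices. We study how quickly such a set can be maintained under edge insertions and deletions when every single update has to be fast.

Censor-Hillel, Haramaty and Karnin \cite{CHK} showed that the greedy MIS of a random order changes in $O(1)$ vertices per update in expectation. Assadi, Onak, Schieber and Solomon gave the first sublinear update time \cite{AOSS18}, and later reached $\tilde O(\sqrt n)$ against an oblivious adversary \cite{AOSS19}. Chechik and Zhang \cite{CZ} and, independently, Behnezhad et al.\ \cite{BDHSS} maintained the random greedy MIS in $O(\log^4n)$ expected time. Blelloch et al.\ \cite{BBDFL} improved this to $O(\log^3n)$.

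An expected bound allows rare but very slow updates. The remedy in \cite{CZ,BDHSS} is the reduction of Bernstein, Forster and Henzinger \cite{BFH}, which runs $\Theta(\log n)$ independent copies and sends queries to a copy that has finished its work. It loses a factor $O(\log^2n)$. This gives $O(\log^6n)$ time with high probability in \cite{CZ}, and $O(\log^5n)$ when applied to \cite{BBDFL}. These results leave open how small the worst-case time can be, and whether more than one order is needed at all.

\subsection{Our contribution}
For an order $\pi$ on $V$, the greedy MIS $M_\pi$ contains a vertex exactly when it contains none of its earlier neighbors. The following definition covers both the main theorem of \cite{CZ}, where $K=1$, and its corollary, where $K=\Theta(\log n)$. Graphs are initially empty and logarithms are binary.

\begin{definition}
A \emph{$K$-order data structure} starts by drawing independent uniformly random orders $\pi_1,\dots,\pi_K$. After each update there must be an index $j$, the \emph{designated} one, such that membership queries are answered according to $M_{\pi_j}$ in the current graph. Queries do not modify the memory.
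\end{definition}

\begin{theorem}\label{upper}
For every constant $c\ge1$ and every $1\le K\le\log n$ there is a $K$-order data structure on the word RAM that is always correct and answers queries in constant time. Against an oblivious adversary, each update takes $O(n^{O(1/K)}\log n)$ time with probability at least $1-n^{-c}$. In particular, an MIS can be maintained in $O(\log n)$ worst-case update time with high probability.
\end{theorem}

One would like constant worst-case time, preferably for a single order. Our second result rules this out. It does not follow from counting changes to the MIS, since a data structure can change many answers by writing one cell.

\begin{theorem}\label{lower}
Consider a $K$-order data structure in the cell-probe model with $O(\log n)$-bit words, free preprocessing and free access to its random bits. Suppose that for every fixed sequence of at most $n$ updates, with probability at least $1-1/n$, it is correct throughout, with at most $t_u$ probes per update and $t_q$ probes per query, where $t_u,t_q\ge1$. Then
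$$\min\{K,\,t_qt_u\}\cdot t_q\cdot\log(Kt_u\log n)=\Omega(\log n).$$
\end{theorem}

Take $t_q=O(1)$ and $K\le\log^{O(1)}n$. The second term of the minimum gives $t_u=\Omega(\log n/\log\log n)$. Then $Kt_u\log n\le t_u^{O(1)}$, so the first term gives $t_u\ge n^{\Omega(1/K)}$.

\begin{corollary}
With constant query time and $K\le\log n$ orders, the optimal high-probability worst-case update time is $(n^{1/K}\log n)^{\Theta(1)}$. It is poly-logarithmic if and only if $K=\Omega(\log n/\log\log n)$. For $K=\lfloor\log n\rfloor$ it lies between $\Omega(\log n/\log\log n)$ and $O(\log n)$.
\end{corollary}

We do not close the last factor $\log\log n$ or match the constants in the exponent. Theorem~\ref{lower} concerns the greedy MIS, and makes no claim about algorithms that may output an arbitrary MIS.

\subsection{Technical overview}
For one order, the algorithm stores the elimination times of \cite{BDHSS,BBDFL} and groups edges into geometric levels as in \cite{AOSS19,CZ}. It is known that the set of vertices disturbed by an update does not grow in expectation \cite{CHK,BBDFL}; related path-counting arguments appear in \cite{YYI,DMM}. We apply the same cancellation to induced paths leaving the disturbed set, which bounds the expected work by a constant.

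The $K$ copies then share one processor, instead of getting equal time as in \cite{BFH}. The scheduler is a variant of randomized multilevel feedback \cite{KP}: every executed instruction has a small chance of demoting its copy.

The lower bound rests on two observations. First, if the failure probability is $1/n$, an oblivious adversary can guess a few updates inside a small gadget, and so behaves as if it knew the orders. We build gadgets in which these few updates force any one of $R$ different \emph{scenarios}, each with its own surviving vertices. For small $K$, the gadget makes the greedy process evaluate a noisy hash circuit. Second, being ready for $R$ scenarios costs about $R$ probes per ordinary update. To show that buffering cannot avoid this cost, we use the epochs of Fredman and Saks \cite{FS} and simulate queries on outdated memory, as in the dictionary lower bounds of \cite{VZ,IP}.

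\section{Preliminaries}
We generate an order from independent exponential \emph{clocks} $r(x)$ of rate $1$. Initially all vertices are alive. When the clock of an alive vertex rings, the vertex joins $M$ and is removed together with its neighbors. Let $e(x)$ be the removal time of $x$, so $x\in M$ if and only if $e(x)=r(x)$.

Fix $O(\log n)$ increasing thresholds, the first at most $n^{-5}$ and the last at least $5\ln n$, with consecutive ratios at most $1.1$. The \emph{level} $\lev(s)$ is the number of thresholds that are at most $s$. The algorithm uses only the order of the clocks and their levels. We choose each threshold $\tau$ so that $\exp(-\tau)$ has $O(\log n)$ binary digits. This information can then be sampled exactly, by drawing $O(\log n)$ digits of each uniform variable $\exp(-r(x))$ and breaking ties with a random permutation.

Let $G,G'$ be fixed graphs that differ in one edge $uv$. Run both with the same clocks, obtaining removal times $e,e'$ and greedy sets $M,M'$. Put
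$$b(x)=\min\{e(x),e'(x)\},\qquad X=\{x\mid e(x)\ne e'(x)\}.$$
Let $H$ be the set of edges $xy\ne uv$ with $x\in X$ and $b(y)>0.9\,b(x)$. It contains every edge other than $uv$ with both ends in $X$. The next lemma is proved in Appendix~\ref{app-infl}.

\begin{lemma}\label{infl}
$\E[\,|H|+|X|^{4/3}\,]=O(1)$.
\end{lemma}

\section{The Main Algorithm}
\subsection{Data structure}
There are $K$ \emph{copies} with independent clocks. A copy stores $M$ and the times $e(x)$, each represented by the vertex whose clock it equals. Every vertex $x$ has one doubly linked \emph{bucket} per level, and the edge $xy$ lies in bucket $\lev(\min\{e(x),e(y)\})$ of both endpoints. A bit mask records the nonempty buckets. So for $s\le e(x)$ we can list the edges $xy$ with $\lev(e(y))\ge\lev(s)$ in constant time plus constant time per edge.

The copies share a log of the updates and a balanced search tree on the edges. The record of an edge has room for its list nodes in all copies. Logging an update, with a pointer to its record, takes $O(\log n)$ time. Each copy works through the log at its own pace. It is \emph{current} if it has finished the log, and \emph{busy} otherwise. Initialization takes $O(n\log^2n)$ time.

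\subsection{Update algorithm}
We first describe the work of one copy. The subroutine $\textsf{Mark}(x,s)$ does nothing if $x$ is marked. Otherwise it marks $x$, puts $x$ in a heap with key $r(x)$, and \emph{collects} all edges $xy$ with $\lev(e(y))\ge\lev(s)$. A collected edge is placed in temporary lists at both endpoints. An update of $uv$ with $r(u)<r(v)$ is handled as follows.
\begin{enumerate}
\item[(1)] Add $uv$ to its buckets, or remove it. If $u\in M$ and $e(v)\ge r(u)$, call $\textsf{Mark}(v,r(u))$.
\item[(2)] While the heap is nonempty, extract its minimum $z$. Compute $e'(z)$ as the minimum of $r(z)$ and all $r(y)$ with $y\in M$ and $yz$ collected. Put $z$ in $M$ if $e'(z)=r(z)$, and outside $M$ otherwise. If this changes the status of $z$, call $\textsf{Mark}(x,r(z))$ for every collected edge $zx$ with $e(x)\ge r(z)$.
\item[(3)] Replace $e$ by $e'$ on the marked vertices. Move the collected edges to their new buckets, and clear the marks and temporary lists.
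\end{enumerate}

We show below that this takes at most $\alpha=O(1)$ instructions in expectation. Set
$$L=\lceil(c+6)\log n\rceil,\qquad B=\lceil65\alpha L\cdot16^{L/K}\rceil .$$
An update never costs a copy more than $O(n^2)$, so Theorem~\ref{upper} is trivial if $B>n^3$. Assume $B\le n^3$.

Each instruction that a copy has to execute is a \emph{unit} of work. Every unit has an independent \emph{label} in $\{0,\dots,L\}$, which is at least $i$ with probability $2^{-i}$ and is revealed when the unit is executed. Each copy has a \emph{class}, initially $0$. After logging update number $a$, we run \emph{round} $a$:
\begin{enumerate}
\item[(i)] For each of $B$ \emph{slots}, take a busy copy of minimum class, if there is one, and execute its next unit. If the label of the unit exceeds the class of the copy, raise the class to that label.
\item[(ii)] Let $h_a$ be the minimum class of a busy copy, or $\infty$ if there is none. \emph{Reset} to class $0$ every copy of class less than $h_a$.
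\item[(iii)] Designate a current copy. If none exists, first run copy $1$ until it is current.
\end{enumerate}
No work arrives during a round, so the minimum busy class never decreases within it. With one list per class, steps (i) and (ii) therefore take $O(B+L)$ time. Moreover, a copy served in round $a$ has class at most $h_a$ when it is chosen.

\subsection{Correctness}
Queries are answered by a current copy, so it suffices to check one copy.

\begin{lemma}\label{correct}
Steps (1)--(3) mark exactly the vertices $x\in X$, each with parameter $b(x)$, and restore the data structure.
\end{lemma}
\begin{proof}
A vertex $x\in X$ is alive in both processes just before $b(x)$ and is then removed in only one. This happens in exactly two situations. Either $x=v$ and $u$ rings while $u,v$ are both alive, which is the test in step (1). Or a neighbor $z\in M\triangle M'$ rings while $x$ is alive in both processes.

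We use induction over the clocks. Consider a vertex $z$. Assume that the marked vertices are those $x\in X$ with $b(x)<r(z)$, and that all earlier vertices have their final status. If $z$ is unmarked, then $z\notin X$, because $b(z)\ge r(z)$ forces $e(z)=e'(z)=r(z)$. Its status is therefore right.

Suppose $z$ is marked and is removed in $G'$ by an earlier neighbor $y$. If $y\notin X$, then $e(y)=r(y)\ge b(z)$, so $z$ collected $yz$. If $y\in X$, then $y$ is already marked, and the one of $y,z$ with smaller $b$ collected $yz$. Hence $e'(z)$ is always computed correctly. A neighbor $x$ is alive in both processes just before $r(z)$ exactly when it is unmarked and $e(x)\ge r(z)$. All such edges $zx$ were collected by $z$, so the right vertices are marked next.

Finally, suppose $xy$ was not collected and $x\in X$. Then $y\notin X$ and $\lev(e(y))<\lev(b(x))$, so the bucket of $xy$ does not change.
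\end{proof}

\subsection{Running time analysis}
\begin{lemma}\label{const}
A copy spends $O(1)$ expected time on each update of a fixed sequence.
\end{lemma}
\begin{proof}
Except with probability $2n^{-4}$, all clocks lie between the first and last thresholds. Then every collected edge belongs to $H\cup\{uv\}$, and the time is $O(1+|H|+|X|\log(1+|X|))$. Apply Lemma~\ref{infl}. In the exceptional case the time is $O(n^2)$.
\end{proof}

We now analyze steps (i) and (ii) alone. This describes the algorithm until the first round that ends without a current copy. Fix a round $t\le T=4n^2$, and put $\bar h_a=\max\{h_a,\dots,h_t\}$ for $a\le t$.

\begin{lemma}\label{few}
In rounds $a\le t$, at most $K$ slots in total reveal a label greater than $\bar h_a$.
\end{lemma}
\begin{proof}
After such a slot, the class of the served copy exceeds all of $h_a,\dots,h_t$. That copy is neither served nor reset again through round $t$.
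\end{proof}

\begin{lemma}\label{witness}
If a copy is busy at the end of round $t$, then one of its units arrived in some round $a\le t$ and has label at least $\bar h_a$.
\end{lemma}
\begin{proof}
Let $i\ge h_t$ be its class. Let $a_0$ be the last round with $h_{a_0}>i$, or $0$ if there is none. A class above $i$ cannot be reset after round $a_0$, and a class at most $i$ is reset in round $a_0$. So the copy left round $a_0$ current and in class $0$. All its later units arrive in rounds with $\bar h_a\le i$. If $i>0$, one of them has label $i$. If $i=0$, any pending unit will do.
\end{proof}

\begin{lemma}\label{sched}
All copies are busy at the end of round $t$ with probability at most $2^{-L}$.
\end{lemma}
\begin{proof}
For $0\le i<L$, the rounds with $\bar h_a\le i$ form a suffix of $1,\dots,t$, say of length $s_i$. They have no idle slots. Put $y_i=\lfloor s_iB/2^{i+5}\rfloor$. We take a union bound over the possible vectors $y$, and write $Y=\sum_iy_i$.

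First fix a vector with $Y\ge L$. Give dummy labels to idle slots, so that the labels of all slots are independent. Count the slots that, for some $i$, have label exactly $i+1$ and are among the last $2^{i+5}y_i$ slots. This is a sum of independent indicators with mean at least $8Y$. If $y$ is the actual vector, the count is at most $K\le Y$ by Lemma~\ref{few}. By the Chernoff bound this has probability at most $e^{-3Y}$. There are at most $2^{Y+L}\le4^Y$ vectors with sum $Y$, so these cases contribute at most $\sum_{Y\ge L}5^{-Y}$.

Now fix one of the at most $4^L$ vectors with $Y<L$. If it is the actual vector, Lemma~\ref{witness} shows that every busy copy has a unit of label $L$ or, for some $i<L$, a unit of label at least $i$ that arrived in the last $\lfloor2^{i+5}(y_i+1)/B\rfloor$ rounds. These events are independent for different copies. By Lemma~\ref{const}, each has probability at most
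$$\alpha T2^{-L}+\sum_{i<L}\frac{32\alpha(y_i+1)}B\le\frac{65\alpha L}B\le16^{-L/K}.$$
These cases contribute at most $4^L16^{-L}$, and the total is at most $2^{-L}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
With probability at least $1-T2^{-L}$, each of the first $T$ rounds takes $O(B)$ time. For longer sequences we rebuild in the background, as in \cite{BFH}. Cut the sequence into phases of $n^2$ updates. In the first half of a phase, initialize a new structure with the same clocks. In the second half, give it one old edge per update and forward the new updates, dropping deletions of edges it has not received. It answers the queries of the next phase. Each structure sees a fixed sequence of at most $T$ updates and only two exist at a time, so an update is slow with probability at most $2T2^{-L}\le n^{-c}$.
\end{proof}

\section{The Lower Bound}
We now prove Theorem~\ref{lower}. Write $q=t_q$. We may assume that $n$ is large and $q\le\log n$. Set
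$$\lambda=Kt_u\lceil\log n\rceil,\quad d=16q,\quad g=8d,\quad R=4001\,gt_u,\quad k=\min\{K,R\},\quad m=100q.$$
Let $\ell$ be a sufficiently large constant multiple of $\lceil\log(RK)\rceil$. All these numbers, as well as $2^\ell$ and the word size, are at most $\lambda^{O(1)}$. Finally, let $\beta$ be a sufficiently large constant power of $\lambda$, and put $N=d\beta^{2m+1}$.

\subsection{Hard graph}
There are $N$ vertices called \emph{variables}. Each has $g$ private neighbors of degree one, its \emph{guards}. To \emph{activate} a variable is to delete the edges to its guards, if they are still present. For each \emph{scenario} $\sigma\in\{0,1\}^\ell$ we partition the variables into blocks of size $d$, and add for each block a \emph{test} vertex adjacent to it. Let $Y_\sigma$ be the set of these $N/d$ tests.

\begin{lemma}\label{expand}
The partitions can be chosen so that any $z\le N/\beta$ tests are adjacent to at least $(d-2)z$ variables.
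\end{lemma}
\begin{proof}
Choose them independently at random, and expose the $dz$ entries of $z$ given blocks one at a time. Each entry repeats an earlier one with conditional probability at most $2dz/N$. The probability that some $z$ tests have $2z$ repeats is at most
$$\binom{2^\ell N}{z}\binom{dz}{2z}\Big(\frac{2dz}N\Big)^{2z}\le\Big(\frac{e^32^\ell d^4z}N\Big)^z\le4^{-z}.$$
These bounds sum to less than $1$.
\end{proof}

The rest of the graph is a \emph{selector}, whose only outside neighbors are tests. An order $\pi$ \emph{selects} $\sigma$ if $Y_\sigma$ is exactly the set of tests with no neighbor in the selector that belongs to $M_\pi$. A \emph{continuation} is a sequence of at most $k$ edge insertions inside the selector. The following lemma is proved in Appendix~\ref{app-sel}.

\begin{lemma}\label{selector}
There is a selector with $N\lambda^{O(1)}$ vertices for which the following holds with probability at least $0.9$ over $\pi_1,\dots,\pi_K$, whichever variables are active. However an index in $[K]$ is assigned to each continuation, there are $R$ continuations after which the assigned orders select $R$ different scenarios.
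\end{lemma}

Call a test $y$ \emph{good} for an order if each of its variables is preceded by one of its own guards, and at least $d/2$ of its variables precede $y$. This has probability at least $1/2-d/(g+1)\ge3/8$, independently for the tests of one scenario. By Hoeffding's inequality, with probability at least $0.9$, a quarter or more of every $Y_\sigma$ is good for each $\pi_j$.

\begin{lemma}\label{test}
Suppose $\pi$ selects $\sigma$ and $y\in Y_\sigma$ is good for $\pi$. If no variable of $y$ is active, then $y\in M_\pi$. If an active variable of $y$ precedes $y$, then $y\notin M_\pi$.
\end{lemma}
\begin{proof}
In the first case each variable of $y$ is dominated by a guard, so $y$ has no neighbor in $M_\pi$. In the second case all other neighbors of that variable are tests outside $Y_\sigma$. These are dominated by the selector, so the variable joins $M_\pi$.
\end{proof}

\subsection{Update sequence}
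The graph has $\nu=\lambda^{O(q)}$ vertices. If the bound of Theorem~\ref{lower} fails with a small enough constant, then $\nu^{4k}\le n$. We assume this and derive a contradiction. The remaining $n-\nu$ vertices stay isolated.

First insert all edges of the graph. Then run \emph{epochs} $m,m-1,\dots,1$, where epoch $i$ activates $n_i=\beta^{2i}$ variables drawn independently and uniformly. Finally apply a continuation. This makes at most $n$ updates.

There are at most $\nu^{2k}\le\sqrt n$ continuations. So for fixed epochs, the data structure meets its guarantee on all of them at once with probability at least $1-n^{-1/2}$. By averaging, we can fix its orders and other random bits so that the two events of probability $0.9$ above hold, and so that with probability at least $1/2$ over the epochs it meets its guarantee on all continuations. Call such an outcome of the epochs \emph{successful}.

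For a successful outcome, apply Lemma~\ref{selector} to the designated indices. We obtain $R$ memory states, each with a designated order and its own scenario. Let $Y$ be the set of all tests of these scenarios, so $|Y|=RN/d$. The \emph{real run} of $y\in Y$ is the query for $y$ in the state of its scenario. The words ``good'' and ``precedes'' refer to the order designated in that state.

\subsection{Probe analysis}
Fix $i$ and the memory just before epoch $i$. An \emph{advice} is a string of $\lfloor n_i/1000\rfloor$ bits. It encodes $R$ distinct scenarios with an index for each, a list of addresses, and $R$ contents for each listed address, one per scenario. It thus defines a set $Y$ as above.

The \emph{simulated run} of $y\in Y$ executes the query for at most $q$ probes. It reads listed addresses from the advice and all others from the memory before epoch $i$. Let $P(y)$ be the set of unlisted addresses it probes. Put $\theta_i=N/\beta^{2i+1}$. An advice is \emph{admissible} if there is a set $Y^*\subseteq Y$ of at least $|Y|/5$ good tests such that
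\begin{itemize}
\item the simulated run of every $y\in Y^*$ answers that $y$ is in the MIS, and
\item every address belongs to $P(y)$ for at most $\theta_i$ tests $y\in Y^*$.
\end{itemize}
For each admissible advice, fix one such $Y^*$. It does not depend on the draws of epoch $i$.

\begin{lemma}\label{advice}
For every successful outcome there are an epoch $i$, an admissible advice, and a set $W$ of at most $n_igt_u$ addresses with the following property. If $y\in Y^*$ is preceded by one of its variables that was drawn in epoch $i$, then $P(y)\cap W\ne\emptyset$.
\end{lemma}
\begin{proof}
The \emph{popularity} of an address is the number of real runs that probe it. Popularities sum to at most $q|Y|$. Hence for some $i\in[m]$, at most $q|Y|/m=|Y|/100$ real runs probe an address with popularity in $(\theta_i,\theta_{i-1}]$.

List the addresses written in later epochs or in the $R$ continuations, and those with popularity above $\theta_{i-1}$. Their number is at most
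$$2gt_un_i/\beta^2+Rkt_u+q|Y|/\theta_{i-1}\le\lambda^{O(1)}n_i/\beta,$$
with an exponent that does not depend on $\beta$. So these addresses, their true contents, and the true scenarios and indices fit in an advice. Let $W$ be the set of unlisted addresses written in epoch $i$. A real run and its simulation agree until they probe $W$.

To see that the advice is admissible, discard three kinds of tests. At most $|Y|/100$ probe an address with popularity in $(\theta_i,\theta_{i-1}]$. At most $|W|\theta_i\le|Y|/100$ probe an address of $W$ with popularity at most $\theta_i$. At most $2n_mR\le|Y|/100$ have an active variable. At least $|Y|/5$ good tests remain. Their real and simulated runs coincide, and the unlisted addresses they probe have popularity at most $\theta_i$. By Lemma~\ref{test} they are in the MIS.

Finally, a test $y\in Y^*$ as in the statement is not in the MIS, by Lemma~\ref{test}. Its two runs disagree, so $P(y)$ meets $W$.
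\end{proof}

\begin{lemma}\label{cover}
Fix $i$, the earlier epochs and an admissible advice. A set $W$ as in Lemma~\ref{advice} exists with probability at most $e^{-n_i/400}$ over the draws of epoch $i$.
\end{lemma}
\begin{proof}
Consider the pairs $(x,y)$ where $y\in Y^*$ and $x$ is a variable of $y$ that precedes it. There are at least $d|Y^*|/2$ of them. Delete $(x,y)$ if $x$ has another neighbor $y'\in Y^*$ with $P(y)\cap P(y')\ne\emptyset$.

Fix an address, and let $Z$ be the set of tests $y\in Y^*$ whose $P(y)$ contains it. As $|Z|\le\theta_i\le N/\beta$, Lemma~\ref{expand} gives $\sum_x\max\{\deg_Z(x)-1,0\}\le2|Z|$. So this address causes at most $4|Z|$ deletions. In total we delete at most $4q|Y^*|=d|Y^*|/4$ pairs, and at least $RN/20$ remain. A variable is in at most $R$ pairs. Hence at least $N/40$ variables are in $R/40$ or more remaining pairs; call them \emph{expensive}.

Two variables \emph{collide} if they are equal, or have neighbors $y,y'\in Y^*$ with $P(y)\cap P(y')\ne\emptyset$. A variable collides with at most $Rqd\theta_i+1\le N/(200n_i)$ variables. So given the past, each draw of epoch $i$ is expensive and collides with no earlier draw of that epoch with probability at least $1/50$. By the Chernoff bound, at least $n_i/100$ draws are of this kind, except with probability $e^{-n_i/400}$. Their remaining pairs give $n_iR/4000>n_igt_u$ pairwise disjoint sets $P(y)$, and $W$ cannot meet them all.
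\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
By Lemmas~\ref{advice} and~\ref{cover} and a union bound over epochs and advice strings, an outcome is successful with probability at most $\sum_{i=1}^m2^{n_i/1000}e^{-n_i/400}<1/2$. This is the desired contradiction.
\end{proof}

\appendix
\section{Missing Proofs}
\subsection{Proof of Lemma~\ref{infl}}\label{app-infl}
Neighbors and paths refer to the graph $F=G\cap G'$. Let $C_s$ be the set of vertices alive in both processes at time $s$, and $D_s$ the set alive in exactly one. Let $d_s(x)$ be the number of neighbors of $x$ in $C_s$. Each vertex of $C_s\cup D_s$ rings at rate $1$, with the following effect.
\begin{itemize}
\item If $y\in C_s$ rings, it and its neighbors leave $C_s\cup D_s$. If $y\in\{u,v\}$ and the other endpoint is in $C_s$, that endpoint moves to $D_s$ and is called the \emph{root}.
\item If $z\in D_s$ rings, its neighbors in $C_s$ move to $D_s$. The vertex $z$, and possibly others, leave $D_s$.
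\end{itemize}
The set $X$ consists of the vertices that ever enter $D_s$, and the root is the first of them.

A \emph{$k$-path} is an induced path $P=x_0\dots x_k$ with $x_1,\dots,x_k\in C_s$. It is \emph{live} if $x_0\in D_s$, and \emph{dormant} if $x_0\in\{u,v\}\cap C_s$. Let $\ext(P)$ be the number of ways to extend it to a $(k+1)$-path. Let $\kappa(P)\ge\ext(P)$ be the number of vertices of $C_s$ adjacent to a vertex of $P$; each of them destroys $P$ when it rings. For a live path,
$$\kappa(P)=\kappa(x_0\dots x_{k-1})+\ext(P),$$
where the first term is $0$ if $k=0$. Let $p_k(s)$ and $w_k(s)$ be the expected numbers of live and dormant $k$-paths. With sums over $k$-paths, put
$$g_k(s)=\E\sum_{P\text{ live}}\kappa(x_0\dots x_{k-1}),\qquad\omega_k(s)=\E\sum_{P\text{ dormant}}\kappa(P).$$
These functions decay exponentially, and $p_k(s)=O_n(s)$ near $0$. All integrals below are over $s\in(0,\infty)$.

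\paragraph{Counting paths.}
Dormant paths are never created, so $w_k'\le-\omega_k\le-w_{k+1}$. Since $w_0(0)=2$, integration by parts and induction give
\begin{equation}\label{dorm}
\int s^kw_{k+1}\le\int s^k\omega_k\le2\,k!.
\end{equation}
A live $k$-path created by a ring of $z\in D_s$ has no neighbor of $z$ after its first vertex. Prefixing $z$ therefore gives a $(k+1)$-path that was live just before the ring. Also, each dormant path becomes live at rate at most $1$. So live $k$-paths are created at expected rate at most $p_{k+1}+w_k$, and destroyed at expected rate at least $g_k+p_{k+1}$. Hence $p_k'\le w_k-g_k$. For $k\ge1$ put $a_k=\int s^{k-2}p_k$ and $\gamma_k=\int s^{k-1}g_k$. Integration by parts yields
\begin{equation}\label{live}
\gamma_k\le2(k-1)!+(k-1)a_k.
\end{equation}

\begin{claim}\label{moments}
For all $k\ge1$, $a_k\le4\,k!$ and $\gamma_k\le4(k+1)!$.
\end{claim}
\begin{proof}
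The second bound follows from the first and \eqref{live}. Summing over live $(k-1)$-paths, we have $p_k=\E\sum\ext(P)$ and $g_k=\E\sum\ext(P)\kappa(P)\ge\E\sum\ext(P)^2$. By Cauchy--Schwarz, $p_k^2\le p_{k-1}g_k$, and so $a_k^2\le a_{k-1}\gamma_k$ for $k\ge2$. Either $a_k<2(k-1)!$, or \eqref{live} gives $\gamma_k\le ka_k$ and thus $a_k\le ka_{k-1}$. It remains to prove $a_1\le4$.

Let $p_0^*,p_1^*$ count only the live paths that do not start at the root, and put $f=p_1-p_1^*$. Then $f$ is the density of the time $\zeta$ at which a ring in $C_s$ removes the root from $D_s$, where $\zeta=\infty$ if this never happens. Let $\tau$ be the first clock of a neighbor of $u$ or $v$ in the greedy MIS of $F-\{u,v\}$, or $\infty$ if there is none. Before time $\tau$, both processes choose the same vertices outside $\{u,v\}$ as the process on $F-\{u,v\}$. Hence $\zeta\ge\tau$, and a root exists only if $\min\{r(u),r(v)\}<\tau$. Given $\tau$, this has probability at most $2\tau$. Therefore $\int f/s=\E[1/\zeta]\le2$.

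Non-root vertices enter $D_s$ at expected rate $p_1$ and leave at expected rate at least $p_1^*$. So $(p_0^*)'\le f$, and $\int p_0^*/s^2\le\int f/s\le2$. As above, $(p_1^*)^2\le p_0^*g_1$, which gives $\int p_1^*/s\le\sqrt{2\gamma_1}\le2$. Thus $a_1\le4$.
\end{proof}

\paragraph{Bounding $|H|$.}
Since $d_s(x)$ is nonincreasing in $s$, averaging over $s\in[0.8\,b(x),0.9\,b(x)]$ gives
$$|H|\le\sum_{x\in X}d_{0.9b(x)}(x)\le9\int\frac1s\sum_{x\in X:\ s<b(x)\le1.25s}d_s(x).$$
Take $x$ in the inner sum. Trace back the rings that brought it into $X$, until reaching either a vertex of $D_s$ or a root created after time $s$. This gives a path $P=x_0\dots x_k$ ending at $x$. It is induced, because the ring of $x_i$ takes all its neighbors out of the common alive set. Also $d_s(x)\le\kappa(P)$ at time $s$.

In the first case $P$ is live at time $s$, $k\ge1$, and $x_0,\dots,x_{k-1}$ ring in this order during $(s,1.25s]$. Given the state at time $s$, this has probability at most $(s/4)^k/k!$. In the second case $P$ is dormant, and the other endpoint of $uv$ must ring first in the same interval. By \eqref{dorm} and Claim~\ref{moments},
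$$\E|H|\le9\sum_{k\ge1}\frac{\gamma_k+a_{k+1}}{4^kk!}+9\sum_{k\ge0}\frac{2\,k!}{4^{k+1}(k+1)!}=O(1).$$

\paragraph{Bounding $|X|$.}
Let $S_s$ be $|D_s|$ plus the number of rings in $D$ so far. Let $\delta_s(y)$ be the number of neighbors of $y$ in $D_s$. The creation of the root takes $S_s$ from $0$ to $1$. After that, a ring of $z\in D_s$ increases $S_s$ by at most $d_s(z)$, and a ring of $y\in C_s$ decreases it by $\delta_s(y)$. Since $\sum_{z\in D_s}d_s(z)=\sum_{y\in C_s}\delta_s(y)$, the linear terms in the drift of $S_s^2$ cancel. Hence
$$\E S_\infty^2\le1+\gamma_1+\E\int\sum_{y\in C_s}\delta_s(y)^2.$$
A vertex $y\in C_s$ is moved to $D_s$ by its neighbors at rate $\delta_s(y)$. When this happens, its $\delta_s(y)$ edges to $D_s$ belong to $H$, and no edge is counted twice in this way. So the last term is at most $\E|H|$, and $\E S_\infty^2=O(1)$.

Let $Q$ be the sum of $d_s(z)^2$ over the $S_\infty$ rings in $D$, each taken just before the ring. Then $\E Q=\gamma_1\le2$, and $|X|\le1+\sqrt{S_\infty Q}$ by Cauchy--Schwarz. As $(S_\infty Q)^{2/3}\le S_\infty^2+Q$, we get $\E|X|^{4/3}=O(1)$. \qed

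\subsection{Proof of Lemma~\ref{selector}}\label{app-sel}
The selector consists of cliques, whose vertices we call \emph{hubs}, and a \emph{pool} of isolated vertices. The MIS vertex of a clique, if there is one, is its \emph{leader}. The pool is $100K$ times larger than the rest of the selector. So with probability at least $0.99$, the first selector vertex $z_j$ of every $\pi_j$ is in the pool. Joining a hub to $z_j$ then keeps that hub out of $M_{\pi_j}$.

A \emph{source} is a clique whose hubs carry strings in $\{0,1\}^\ell$, each string equally often. A given outside vertex precedes the $i$-th of $Q$ hubs with probability $i/(Q+1)$. We use this whenever we make cliques large enough for their first hubs to precede other vertices. Each use costs a factor $\lambda^{O(1)}$ in size.

\paragraph{The case $k=R$.}
Use one source, and join each test of $Y_\sigma$ to all hubs whose string is not $\sigma$. Make the source so large that, with probability at least $0.99$, its first $R$ hubs in each order precede all tests. With probability at least $1-(KR)^22^{-\ell}\ge0.99$, these $KR$ hubs have distinct strings.

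Start from the empty continuation. If the present continuation is assigned $j$, record the string of the leader in $\pi_j$, which is the selected scenario. Then append the edge from that leader to $z_j$. This advances the leader of $\pi_j$ to its next hub and changes no other leader. So the first $R$ recorded scenarios are distinct.

\paragraph{The case $k=K$: construction.}
Fix a bipartite graph on $\ell+\ell$ vertices, with maximum degree at most $60$, in which any $\ell/4$ or more left vertices have at least $0.9\ell$ neighbors. A union of $60$ random perfect matchings fails with probability at most $4^\ell\,0.9^{15\ell}<1$, so such a graph exists.

Take a complete binary tree with $J=2^h$ leaves, where $RK\le J<2RK$. Each leaf is a source. Each internal node consists of $\ell$ cliques called \emph{gates}. We also view a source as $\ell$ gates, whose outputs are the bits of a hub's string. The \emph{inputs} of a gate are the gates of its two children to which it is joined by the fixed bipartite graph, with the child on the left. A gate is a \emph{consumer} of its inputs.

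Each hub of an internal gate has a \emph{type} $(a,o)$, where $a$ has one bit per input and $o$ is an output bit. It is adjacent to those hubs of each input whose output disagrees with $a$. A gate at height $i\ge1$ has $\mu_i=\mu\rho^{2(h-i)}$ hubs of every type, where $\rho$ is a large integer constant. A test of $Y_\sigma$ is adjacent to the hubs of the $p$-th root gate whose output differs from $\sigma_p$, for every $p$.

Choose $\mu=N\lambda^{O(1)}$, and then the size of the sources, so that the following hold with probability at least $0.97$.
\begin{itemize}
\item In every order, each type of each root gate has a hub that precedes all tests.
\item In every order, the first two hubs of each source precede all tests and all internal hubs.
\item For each source, its first two hubs in the $K$ orders are $2K$ distinct vertices.
\end{itemize}
Since $\rho^{2h}=J^{O(1)}$, the selector has $N\lambda^{O(1)}$ vertices.

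Given a string for each source, delete the hubs at height $1$ that disagree with these strings and run the greedy process on the internal gates alone. Call this a \emph{run}. Every gate has a type that agrees with the final leaders of all its inputs that have one. The earliest hub of that type can be dominated only by its own clique or by a consumer. Consequently:
\begin{quote}
$(*)$ If the earliest hub of each type of a gate precedes all hubs of its consumers, then the gate has a leader, no later than the last of those earliest hubs.
\end{quote}
In particular every root gate has a leader, and their outputs form the \emph{result} of the run. Under the events above, these leaders precede all tests. So in the full graph an order selects the result of the run defined by its source leaders.

\begin{claim}\label{hash}
Fix two choices of source strings that differ in at least $\ell/4$ bits at some source. The two runs have the same result with probability at most $Je^{-\Omega(\ell)}$ over the clocks of the internal hubs.
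\end{claim}
\begin{proof}
The \emph{window} of height $i$ is $[1/(\rho\mu_i),\rho/\mu_i)$. It ends where the window of height $i+1$ begins. A gate is \emph{regular} if the earliest hub of each of its types rings in its window. Gates are regular independently, each with probability at least $1-2^{121}(1/\rho+e^{-\rho})$.

Call a gate \emph{safe} if all internal gates within distance two of it in the wiring are regular. These gates lie in at most ten tree nodes, and an irregular gate makes only $O(1)$ gates unsafe. So for a large enough constant $\rho$, Hoeffding's inequality shows that every node has at least $0.9\ell$ safe gates, except with probability $Je^{-\Omega(\ell)}$. Condition on a set of regular gates with this property.

By $(*)$, every input of a safe gate has a leader before the gate's window begins. Let $a$ be the vector of their outputs. No consumer of the gate rings before this window ends. So the leader of the gate is its earliest hub of type $(a,0)$ or $(a,1)$, and it rings within the window.

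Call an internal gate \emph{split} if in both runs it has a leader by the end of its window, and the two outputs differ. Call a source gate split if its two bits differ. We walk from the given source to the root, showing that each node has at least $\ell/4$ split gates.

Suppose a child has that many. Condition on all clocks except those of the regular gates of its parent. This determines both runs up to the start of the parent's window. In particular it determines the split gates of the child and the input vectors of the parent's safe gates. At least $0.8\ell$ gates of the parent are safe and have a split input, so their input vectors differ between the two runs. Given regularity, the earliest clocks of different types are still independent and identically distributed. Hence these gates are split independently with probability $1/2$. At least $\ell/4$ are split, except with probability $e^{-\Omega(\ell)}$. A union bound over the $h$ steps finishes the proof.
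\end{proof}

\paragraph{The case $k=K$: continuations.}
We use one continuation for each source. For every $j\in[K]$, it joins $z_j$ to the first hub of that source in $\pi_j$. In every order, the leader of that source becomes its second hub, and the other sources keep their leaders.

The strings of the first two hubs of a source are independent of the internal clocks, and differ in at least $\ell/4$ bits except with probability $e^{-\Omega(\ell)}$. Apply Claim~\ref{hash} to every order and every pair of continuations. Except with probability $KJ^3e^{-\Omega(\ell)}\le0.01$, each order selects $J$ different scenarios after the $J$ continuations. Some index is assigned to at least $J/K\ge R$ of these continuations, which proves the lemma. \qed

\end{document}
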